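# DISTRIBUTION FREE GOODNESS-OF-FIT TESTS FOR REGRESSION ERRORS WITH PROPORTIONALLY MANY PARAMETERS

Claude

*Autonomous unpublished manuscript*

We consider fitting an error distribution in a linear model with an arbitrary design whose dimension $p$ may be proportional to the sample size $n$. A transform of the least squares residuals is shown to converge to a Brownian bridge whenever $\limsup p/n<1$. Two sharp thresholds govern power. If $\limsup p/n<1/2$, a single test detects every $n^{-1/2}$-alternative other than a shift, whatever the design. At $p=n/2$ this may be impossible for all tests. The power available with a known regression function is attainable if and only if $p=o(n)$. For smooth, light tailed errors we characterize the designs that permit omnibus testing at the rate $n^{-1/2}$. For normal errors we find the power envelope of every design and show that the transform attains it.

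**1. Introduction.** This paper determines how many parameters a linear regression may have before its error distribution can no longer be tested at the parametric rate. It also provides asymptotically distribution free (ADF) tests that work up to this limit.

Let $V=V_n\subset\mathbb R^n$ be the column space of a nonrandom design, of dimension $p=p_n$. One observes $Y=\mu+\varepsilon$, where $\mu\in V$ is unknown and $\varepsilon_1,\dots,\varepsilon_n$ are i.i.d. The hypothesis is
$$H_0:\ \text{the errors have distribution function }F .$$
The alternatives are error laws $A_n\ll F$ with
$$\Big(\frac{dA_n}{dF}\Big)^{1/2}=1+\frac{a}{2\sqrt n}+r_n,\qquad \int a\,dF=0,\qquad n\int r_n^2\,dF\to0. \tag{1.1}$$
We call $a\in L_2(F)$ the direction of the alternative. With $\phi$ the characteristic function of $F$, the following conditions are assumed throughout.

- **(F1)** $F$ has mean 0, variance 1 and a finite fourth moment. Its density $f$ is absolutely continuous, $\{f>0\}$ is an interval, and $\psi:=f'/f\in L_2(F)$.
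- **(F2)** Either $\phi$ has no real zero, or $\int e^{c|y|}dF(y)<\infty$ for some $c>0$.
- **(D)** $V$ contains the constant vector, and $\limsup p/n<1$.

The standardized normal, logistic, Laplace and Student laws (the last with more than four degrees of freedom) qualify. Multiples of $\psi$ are called *location directions*. They are absorbed by the intercept.

For a fixed number of parameters, Khmaladze and Koul (2004) showed that a martingale transform makes the residual empirical process ADF at no cost in power. Khmaladze and Koul (2009) extended this to nonparametric regression. Both papers rest on a first order expansion of the residual process, and this expansion fails when $p$ is large. Portnoy (1986) found a nonvanishing bias when $p\asymp\sqrt n$, and Mammen (1996) showed that the bias dominates when $p^2/n\to\infty$. For arbitrary designs, Chen and Lockhart (2001) obtained the classical limit under $p^3\log^2p=o(n)$. Martingale transforms in growing dimension are studied by Tan, Guo and Zhu (2022), under $p^3\log^6n=o(n)$, and by Tan, Tang and Zhu (2026). These two papers test the form of the regression rather than the error law.

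For $p\asymp n$, the closest work known to us is Meester and Lockhart (1988). They proved weak convergence of the residual process for normal errors in one-way layouts, with a limit that depends on the layout. Bai, Pan and Yin (2018) gave a central limit theorem for sums of powers of residuals, and El Karoui and Purdom (2018) deconvolved residuals for use in the bootstrap. We know of no earlier ADF test, or bound on local power, for general designs in this range.

We prove the following.

1. A transform of the residuals converges to a Brownian bridge for every design satisfying (D). No condition on the leverages is needed (Theorem 3.1).
2. If $\limsup p/n<1/2$, the resulting Cramér–von Mises test detects every nonlocation direction, for every design. The constant $1/2$ is sharp for all tests (Theorem 4.1).
3. For smooth, light tailed $F$, all such directions are detectable if and only if the odd power sums of the entries of the residual projection are of order $n$. This criterion does not involve $F$ (Theorem 4.2).
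4. The unknown regression function costs no power if and only if $p=o(n)$ (Theorem 5.1).
5. For normal errors, the power envelope is explicit for every design and is attained (Theorem 5.2).

Several ingredients have precedents. Power sums of the residual projection occur in Anscombe (1961), and our use of principal components follows Durbin, Knott and Taylor (1975). The contrast between cells of size two and three goes back to Kotlarski (1967). Our argument for the constant $1/2$ is related to the functional equations in Kagan, Linnik and Rao (1973), and leverages below $1/2$ appear in the covariance estimation of Cattaneo, Jansson and Newey (2018). The normal approximation uses a theorem of Chatterjee (2008).

Section 2 introduces the basic process and Section 3 transforms it. Sections 4 and 5 treat detectability and efficiency. Section 6 allows an unknown scale.

**2. A corrected residual process.**

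2.1. *The process.* Expectations refer to $H_0$, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$, applied to functions, refer to $L_2(F)$. Constants $C$ depend neither on $n$ nor on the design. Put $S_n(a)=n^{-1/2}\sum_i a(\varepsilon_i)$. The likelihood ratio of (1.1) to $H_0$ is uniformly integrable and equals
$$\exp\{S_n(a)-\|a\|^2/2\}+o_p(1). \tag{2.1}$$

Let $P$ be the orthogonal projection onto $V$, let $Q=I-P$, and let $R=QY=Q\varepsilon$ be the vector of residuals. Recall that $\sum_lQ_{il}^2=Q_{ii}$ and $\sum_iQ_{ii}=n-p$. Define
$$\lambda_{jn}=\frac1n\sum_{i,l}Q_{il}^{\,j}=\frac1n\Big\|\sum_l q_l^{\otimes j}\Big\|^2, \tag{2.2}$$
where $q_l$ is the $l$th column of $Q$. Thus $\lambda_{jn}\ge0$. For even $j$, the diagonal terms alone give $\lambda_{jn}\ge(1-p/n)^j$.

Let $\mathbb T$ be the largest open interval about 0 on which $\phi\ne0$. For $t\in\mathbb T$ set $\phi_i(t)=Ee^{\mathrm itR_i}=\prod_l\phi(tQ_{il})$. Since $|\log\phi(s)|\le Cs^2$ on compact subsets of $\mathbb T$, for each fixed $t$ we have
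$$|1/\phi_i(t)|\le C,\qquad |1/\phi_i(t)-1/\phi(t)|\le CP_{ii}. \tag{2.3}$$
Introduce
$$g_{i,t}(y)=\frac{e^{\mathrm ity}}{\phi_i(t)}-1-\mathrm ity,\qquad b_t(y)=\frac{e^{\mathrm ity}}{\phi(t)}-1-\mathrm ity,$$
and
$$Z_n(x,t)=n^{-1/2}\sum_{i=1}^n\mathbb I\{Q_{ii}\ge x\}\,g_{i,t}(R_i),\qquad 0\le x\le1,\quad t\in\mathbb T.$$
Division by $\phi_i(t)$ removes the bias exactly, so that $Eg_{i,t}(R_i)=0$. The linear term gives $Eg'_{i,t}(R_i)=0$. This prevents one error from moving the sum appreciably through many residuals at once.

2.2. *Limit and shift.* The first proposition is stated for general matrices, because it will be applied to several.

PROPOSITION 2.1. *Fix $K$. For each $n$, let $\varepsilon_1,\dots,\varepsilon_N$ be i.i.d. $F$, let $U$ be an $N'\times N$ matrix of operator norm at most $K$, where $N,N'\le Kn$, and let $c\in[-K,K]^N$. Put $r=U\varepsilon$. Let $g_i$ be real functions whose derivatives of orders $2,3,4$ are bounded by $K$, with $Eg_i(r_i)=Eg_i'(r_i)=0$. Then*
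$$G_n=n^{-1/2}\Big(\sum_ig_i(r_i)+c^T\varepsilon\Big)$$
*has bounded variance. Moreover, $G_n\to_dN(0,\sigma^2)$ along every subsequence on which $\operatorname{Var}G_n\to\sigma^2$.*

For a direction $a$, put $\eta_a(s)=\int b_s\,a\,dF$.

PROPOSITION 2.2. (i) *Any finite collection of the variables $Z_n(x,t)$ and $S_n(a)$ is asymptotically normal in the sense of Proposition 2.1, and*
$$d_n(x,t;a):=E\,Z_n(x,t)S_n(a)=\frac1n\sum_i\mathbb I\{Q_{ii}\ge x\}\sum_l\eta_a(tQ_{il}). \tag{2.4}$$

(ii) *One has $\eta_a(s)=s^2\theta_a(s)$ with $\theta_a$ continuous on $\mathbb T$, and analytic if $F$ has an exponential moment. It vanishes identically if and only if $a$ is a location direction.*

(iii) *If $\eta_a(s)=cs^j+o(|s|^j)$ as $s\to0$, with $j\ge2$, then $d_n(0,t;a)=t^j\{c\lambda_{jn}+o(1)\}$ as $t\to0$, uniformly in $n$.*

2.3. *Proofs.* We begin with a variance bound. Let $\varepsilon^{(l)}$ be $\varepsilon$ with its $l$th coordinate set to 0, and let $e_l$ be the $l$th unit vector. For a twice differentiable $\Lambda$, put
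$$M_l=\sup_{|u|\le|\varepsilon_l|}|\partial_l^2\Lambda(\varepsilon^{(l)}+ue_l)|.$$
Then
$$|\Lambda(\varepsilon)-\Lambda(\varepsilon^{(l)})|\le|\varepsilon_l|\,|\partial_l\Lambda(\varepsilon^{(l)})|+\varepsilon_l^2M_l,\qquad |\partial_l\Lambda(\varepsilon^{(l)})-\partial_l\Lambda(\varepsilon)|\le|\varepsilon_l|M_l. \tag{2.5}$$
As $\varepsilon_l$ is independent of $\varepsilon^{(l)}$, the Efron–Stein inequality gives
$$\operatorname{Var}\Lambda(\varepsilon)\le C\,E\|\nabla\Lambda(\varepsilon)\|^2+C\sum_lE(1+\varepsilon_l^4)M_l^2. \tag{2.6}$$

PROOF OF PROPOSITION 2.1. Let $\Lambda(y)=\sum_ig_i((Uy)_i)+c^Ty$. Here $M_l\le K^3$. Each $g_i'(r_i)$ is a centered Lipschitz function of a variable with bounded variance, so $E\|\nabla\Lambda(\varepsilon)\|^2\le Cn$. Hence (2.6) bounds $\operatorname{Var}G_n$.

*Step 1: truncation.* Fix $L$. Put $\xi_l=\varepsilon_l$ if $|\varepsilon_l|\le L$, and let $\xi_l$ be the symbol $*$ otherwise. Set $\bar\Lambda(\xi)=E[\Lambda(\varepsilon)\mid\xi]$. The Efron–Stein inequality, applied conditionally on $\xi$, and (2.5) yield
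$$E(\Lambda-\bar\Lambda)^2\le\sum_lE\,\mathbb I\{|\varepsilon_l|>L\}\{\Lambda(\varepsilon)-\Lambda(\varepsilon^{(l)})\}^2\le Cn\int_{|y|>L}(1+y^4)\,dF.$$
It therefore suffices to treat $\bar\Lambda/\sqrt n$ for fixed $L$. From now on constants may depend on $L$.

*Step 2: second differences.* If $g$ is one of the $g_i$, then
$$g(r+u+v)-g(r+u)-g(r+v)+g(r)=uv\,g''(r)+v\rho(u)+u\rho(v)+O(u^2v^2),$$
where $\rho(u)=g'(r+u)-g'(r)-ug''(r)=O(u^2)$. For $y,u,v\in\mathbb R^N$ let
$$h_{lk}=\Lambda(y+u_le_l+v_ke_k)-\Lambda(y+u_le_l)-\Lambda(y+v_ke_k)+\Lambda(y).$$
The matrix $(U_{il}^2)$ has row and column sums at most $K^2$, and hence norm at most $K^2$. Apply the expansion with the steps $U_{il}u_l$ and $U_{ik}v_k$, and use Cauchy–Schwarz in $i$ on each of its four terms. For all $s,z\in\mathbb R^N$ this gives
$$\Big|\sum_{l,k}s_lz_kh_{lk}\Big|\le C\Big(\sum_ls_l^2(1+u_l^4)\Big)^{1/2}\Big(\sum_kz_k^2(1+v_k^4)\Big)^{1/2}. \tag{2.7}$$

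Now fix any three values $\xi,\xi',\xi''$. For $l\ne k$, let $H_{lk}$ be the mixed second difference of $\bar\Lambda$ at $\xi$ under the replacements $\xi_l\to\xi_l'$ and $\xi_k\to\xi''_k$. Put $H_{ll}=0$. Fill in every $*$ by an independent draw from the law of $\varepsilon_1$ given $|\varepsilon_1|>L$, obtaining vectors $y,y',y''$. Then $H_{lk}=Eh_{lk}$ for $l\neq k$, with $u=y'-y$ and $v=y''-y$. The coordinates of $u$ and $v$ have bounded fourth moments, and $|h_{ll}|\le C|u_lv_l|$. Taking expectations in (2.7) shows that
$$\|H\|_{\rm op}\le C\quad\text{for all }\xi,\xi',\xi''. \tag{2.8}$$

*Step 3: first differences.* Let $\xi$ be random again and let $\xi'$ be an independent copy. Write $\xi^A$ for $\xi$ with the coordinates in $A$ taken from $\xi'$. For $l\notin A$ put
$$D_l^A=\bar\Lambda(\xi^A)-\bar\Lambda(\xi^{A\cup\{l\}}),\qquad D_l=D_l^{\emptyset}.$$
These two variables have the same law.

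Condition on $(\xi_l,\xi_l')$. The changes in $D_l$ caused by resampling one other coordinate at a time form a row of a matrix $H$. By (2.8), their squares sum to at most $C$. Applying the Efron–Stein inequality to $D_l$, and then to the square of the centered $D_l$, bounds its conditional fourth central moment. Its conditional mean is bounded by (2.5), because $E\partial_l\Lambda(\varepsilon)=c_l$. Hence $ED_l^4\le C$.

*Step 4: normal approximation.* Put $T_A=\sum_{l\notin A}D_lD_l^A$ and $\tau^2=\operatorname{Var}\bar\Lambda$. Theorem 2.2 of Chatterjee (2008) bounds the Wasserstein distance between the law of $\bar\Lambda/\tau$ and $N(0,1)$ by
$$\frac{(\operatorname{Var}T)^{1/2}}{\tau^2}+\frac1{2\tau^3}\sum_lE|D_l|^3,\qquad T=\frac12\sum_{A\subsetneq\{1,\dots,N\}}\frac{T_A}{\binom N{|A|}(N-|A|)}.$$
The weights in $T$ sum to at most $1+\log N$.

Resample $\xi_k$. The terms of $T_A$ with $l\ne k$ change in total by
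$$\sum_{l\notin A}\big(H_{lk}D_l^A+H'_{lk}D_l+H_{lk}H'_{lk}\big),$$
where $H$ and $H'$ are, up to sign, second difference matrices at $\xi$ and $\xi^A$, with some entries replaced by zero through deletion of whole rows or columns. By (2.8), the squares of these changes sum over $k$ to at most $C\{N+\sum_{l\notin A}(D_l^2+(D_l^A)^2)\}$. The term with $l=k$ has bounded second moment by Step 3. Resampling $\xi_k'$ is handled in the same way, with $H=0$.

Thus $\operatorname{Var}T_A\le Cn$ by the Efron–Stein inequality. If $\tau^2/n$ has a positive limit, the Wasserstein distance is $O(n^{-1/2}\log n)$. If $\tau^2/n\to0$, there is nothing to prove. □

PROOF OF PROPOSITION 2.2. (i) Suppose first that $a$ is a constant plus a smooth function of compact support. Apply Proposition 2.1 to real linear combinations, with $U$ formed by stacking $Q$ and $I$. The term $y\int a'dF$ is removed from $a$ and placed in $c^T\varepsilon$. General $a$ follow by approximation in $L_2(F)$. By independence, $Eg_{i,t}(R_i)a(\varepsilon_l)=\eta_a(tQ_{il})$, which gives (2.4).

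(ii) Continuity follows from the bound $|b_s(y)|\le Cs^2(1+y^2)$, valid on compact subsets of $\mathbb T$. Under an exponential moment, the Fourier transforms of $f$ and $af$ are analytic in a strip. The identity $\eta_a\equiv0$ says that $\int e^{\mathrm isy}a\,dF=\mathrm is\phi(s)\int ya\,dF$ on $\mathbb T$. By (F2) this then holds on $\mathbb R$, and so $af=-f'\int ya\,dF$. Conversely, $\eta_\psi\equiv0$.

(iii) This follows from (2.4) and $n^{-1}\sum_{i,l}|Q_{il}|^j\le1$. □

**3. A distribution free transform.** List the real and imaginary parts of $Z_n(x,t)$, for rational $(x,t)$, in a fixed order as $Z_{n1},Z_{n2},\dots$. Define a random element $X_n$ of $\ell_2$ by
$$X_{nm}=2^{-m}Z_{nm}\big/\max\{1,(\operatorname{Var}Z_{nm})^{1/2}\}.$$
Its covariance operator is known under $H_0$, since $Ee^{\mathrm i(tR_i+sR_k)}=\prod_l\phi(tQ_{il}+sQ_{kl})$. Let $\nu_{1n}\ge\nu_{2n}\ge\cdots$ be its eigenvalues, with orthonormal eigenvectors $v_{jn}$. Define the *components* $\zeta_{jn}=\nu_{jn}^{-1/2}v_{jn}^TX_n$, taken to be zero when $\nu_{jn}=0$, and put
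$$w_n(u)=\sum_{j\ge1}\zeta_{jn}\frac{\sqrt2\sin\pi ju}{\pi j},\qquad\omega_n^2=\int_0^1w_n^2\,du=\sum_{j\ge1}\frac{\zeta_{jn}^2}{\pi^2j^2}.$$
Almost surely, $X_n$ can be recovered from $w_n$.

The $\omega^2$-test rejects when $\omega_n^2$ exceeds the classical Cramér–von Mises critical value of level $\alpha$. We say that it *detects* $a$ if two things hold: the lower limit of its power against $a$ exceeds $\alpha$, and the lower limit of its power against $ca$ tends to 1 as $c\to\infty$. It is *omnibus* if it detects every nonlocation direction. Put $\delta_{jn}(a)=E\zeta_{jn}S_n(a)$.

THEOREM 3.1. *The following hold for every sequence of designs satisfying* (D).

(i) *Under $H_0$, $w_n$ converges in distribution in $L_2[0,1]$ to a standard Brownian bridge. In particular, $\omega_n^2$ has the Cramér–von Mises limit law.*

(ii) *Under* (1.1), $(\zeta_{jn}-\delta_{jn}(a))_{j\le J}\to_dN(0,I_J)$ *for every $J$.*

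(iii) *The $\omega^2$-test detects $a$ if, for some finite set of rational points $(x,t)$,*
$$\liminf_n\max_{(x,t)}|d_n(x,t;a)|>0. \tag{3.1}$$

The null law of $\omega_n^2$ does not depend on $\mu$. Exact critical values may therefore be used instead, with the same asymptotic results.

PROOF. Let $\Delta_n(a)=EX_nS_n(a)\in\ell_2$. Bessel's inequality and the minimax principle give
$$\sum_j\delta_{jn}^2(a)\le\|a\|^2,\qquad\|\Delta_n(a)\|^2=\sum_j\nu_{jn}\delta_{jn}^2(a),\qquad\nu_{jn}\le\sum_{m\ge j}4^{-m}. \tag{3.2}$$
Each $\operatorname{Var}Z_{nm}$ is bounded in $n$, so (3.1) implies $\liminf\|\Delta_n(a)\|>0$.

We first show that $\liminf_n\nu_{Jn}>0$ for every $J$. Choose bounded, compactly supported $a_k$ such that $\int y^ra_k\,dF$ vanishes for $0\le r<2k$ but not for $r=2k$. Let $\mathcal E$ be the span of $a_2,\dots,a_{J+1}$. Every nonzero $a\in\mathcal E$ has $\eta_a(s)=cs^j+o(|s|^j)$ with $c\ne0$ and $j$ even. By Proposition 2.2(iii) and the lower bound following (2.2), such an $a$ satisfies (3.1).

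The linear maps $\Delta_n$ are uniformly bounded and the unit sphere of $\mathcal E$ is compact. Hence $\|\Delta_n(a)\|\ge c_0\|a\|$ on $\mathcal E$, for some $c_0>0$ and all large $n$. Choose a unit vector $a\in\mathcal E$ with $\delta_{jn}(a)=0$ for all $j<J$. Then (3.2) gives $\nu_{Jn}\ge c_0^2$.

Now fix any direction $a$. Pass to a subsequence along which all covariances, all eigenvalues and all coordinates of the eigenvectors converge, and $\delta_{jn}(a)\to\delta_j$. We have $E\sum_{m>M}X_{nm}^2\le4^{-M}$. By the bound on the eigenvalues, $\zeta_{1n},\dots,\zeta_{Jn}$ are therefore approximated in $L_2$, uniformly in large $n$, by bounded linear combinations of finitely many $Z_{nm}$. Proposition 2.2(i) shows that $(\zeta_{1n},\dots,\zeta_{Jn},S_n(a))$ has a normal limit with the limiting covariances. Part (ii) follows from (2.1) and Le Cam's third lemma.

Since $E\sum_{j>J}\zeta_{jn}^2/(\pi j)^2\le1/J$, part (i) follows from the Karhunen–Loève expansion of the bridge. By contiguity the same tail is negligible under (1.1). Along the subsequence, therefore,
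$$\omega_n^2\to_d\sum_j(N_j+\delta_j)^2/(\pi j)^2,$$
with independent standard normal $N_j$. Under (3.1), the relations (3.2) bound $\sum_j\delta_j^2/j^2$ below by a positive constant that does not depend on the subsequence. A noncentral $\chi^2_1$ variable is stochastically strictly larger than a central one, and $\delta_j$ is linear in $a$. This proves (iii). □

**4. Designs that permit testing at the parametric rate.**

4.1. *The threshold $n/2$.* Define the power envelope
$$\beta_n(a)=\sup_\chi\inf_{\mu\in V}E_{\mu,A_n}\chi,$$
where $\chi$ ranges over all tests that have level $\alpha$ for every $\mu\in V$. By the Hunt–Stein theorem for the translation group [Lehmann and Romano (2005), Theorem 8.5.1], the supremum is unchanged if $\chi$ is required to be a function of $R$.

THEOREM 4.1. (i) *If $\limsup p/n<1/2$, the $\omega^2$-test is omnibus, whatever the designs.*

(ii) *It is also omnibus, for any $p$ allowed by* (D), *if $\max_{i\ne l}|Q_{il}|\to0$.*

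(iii) *Let $F$ be symmetric and let $p_n$ be any sequence with $1/2\le\limsup p_n/n<1$. There are designs of dimension $p_n$ such that $\liminf\beta_n(a)=\alpha$ for every odd function $a$, however large its norm.*

Thus, with fewer than $n/2$ parameters in the sense of (i), no arrangement of the covariates can hide a departure from $F$. With $n/2$ parameters, skewness can be invisible to all tests.

4.2. *A characterization.* For regular $F$, the favorable designs can be described completely.

THEOREM 4.2. *Suppose that $F$ has an exponential moment, and that $f$ is positive and smooth with $f^{(k)}/f\in L_2(F)$ for all $k$. The following are equivalent.*

(a) *The $\omega^2$-test is omnibus.*

(b) *For every nonlocation direction $a$ there is a $c$ with $\liminf\beta_n(ca)>\alpha$.*

(c) *$\liminf_n\lambda_{jn}>0$ for every odd $j\ge3$.*

The assumptions cover normal, logistic and Gumbel errors. Statement (b) allows a different test for each alternative. So the single $\omega^2$-test succeeds whenever success is possible at all.

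4.3. *Proofs.*

PROOF OF THEOREM 4.1. In (i) and (ii), let $a$ be a nonlocation direction and write $\theta=\theta_a$. We verify (3.1).

(i) Choose a rational $\gamma>0$ with $n^{-1}\sum_iQ_{ii}\ge1/2+2\gamma$ for large $n$. Then at least $\gamma n$ indices have $Q_{ii}\ge x_0:=1/2+\gamma$. By (F2) and Proposition 2.2(ii), there is a $T>0$ with $[-2T,2T]\subset\mathbb T$ and
$$M:=\max_{|s|\le T}|\theta(s)|>0.$$
Let $\theta_0$ be a value of $\theta$ on $[-T,T]$ of modulus $M$. Choose a nonzero rational $s\in[-T,T]$ and an $h>0$ such that $|\theta(s')-\theta_0|\le\gamma M/2$ whenever $|s'-s|\le2Th$.

Split $[x_0,1]$ into finitely many intervals with rational endpoints and length at most $h$. Take them open on the right, except for the last. For such an interval $B$, with right endpoint $x_B$, put $t=s/x_B$.

Suppose $Q_{ii}\in B$. Then $\sum_{l\ne i}Q_{il}^2=Q_{ii}-Q_{ii}^2\le Q_{ii}^2$. Hence $|tQ_{il}|\le T$ for all $l$, and also $|tQ_{ii}-s|\le2Th$. Separating the term $l=i$, we find
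$$\operatorname{Re}\frac{\bar\theta_0}{M}\sum_lQ_{il}^2\,\theta(tQ_{il})\ \ge\ Q_{ii}^2\Big(M-\frac{\gamma M}2\Big)-(Q_{ii}-Q_{ii}^2)M\ \ge\ \frac{\gamma M}2. \tag{4.1}$$

For each large $n$, some $B$ contains a fixed positive fraction of the $Q_{ii}$. Sum (4.1) over these $i$ and multiply by $t^2/n$. This bounds from below the modulus of a difference of two values of $d_n(\cdot,t;a)$, or of a single value if $B$ is the last interval. Only finitely many points $(x,t)$ are involved, so (3.1) holds.

(ii) If $\theta(0)\ne0$, use Proposition 2.2(iii) with $j=2$. Suppose that $\theta(0)=0$. For each fixed $t$, the sum $\sum_{l\ne i}Q_{il}^2\theta(tQ_{il})$ then tends to 0 uniformly in $i$. By (D), a fixed positive fraction of the $Q_{ii}$ exceed some rational $x_0>0$. By (F2) there is a rational $s$ with $\theta(s)\ne0$ and $s/x_0\in\mathbb T$. Partition $[x_0,1]$ as above, finely enough that $|\theta(tQ_{ii})-\theta(s)|\le|\theta(s)|/2$ on each interval. The diagonal terms now give (3.1).

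(iii) Take a subsequence on which $p/n$ has a limit of at least $1/2$, and use one-way layouts. If $p\ge n/2$, take $n-p$ cells of size two and $2p-n$ cells of size one. Otherwise take $p-1$ cells of size two and one cell with the remaining $o(n)$ observations. Then $R$ is a function of the differences within pairs and of the errors in the remaining cell, if there is one.

Suppose first that $a$ is bounded and $dA_n=(1+a/\sqrt n)\,dF$. The density of a difference is
$$\int f(y+z)f(z)\big[1+n^{-1/2}\{a(y+z)+a(z)\}+O(n^{-1})\big]dz.$$
The substitution $z\mapsto-y-z$ shows that the middle term integrates to zero. Each pair thus contributes $O(n^{-2})$ to the squared Hellinger distance, and the remaining cell contributes $o(1)$. So the two laws of $R$ merge in total variation.

For sequences (1.1) with directions $a$ and $a'$, the upper limit of the total variation distance between the laws of $\varepsilon$ is at most $C\|a-a'\|$. The general case follows by approximation. □

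The remaining impossibility proofs use one observation. *If $G\in L_1(\mathbb R^n)$ has a Fourier transform that vanishes on $V^\perp$, then*
$$\int\chi(Qy)G(y)\,dy=0\quad\text{for every bounded measurable }\chi. \tag{4.2}$$
Indeed, the image under $Q$ of the measure $G\,dy$ has zero Fourier transform.

PROOF OF THEOREM 4.2. Clearly (a) implies (b). Assume (c). For a nonlocation direction, $\eta_a$ is analytic and not identically zero, so it has a leading term $cs^j$ with $j\ge2$. Now $\lambda_{jn}$ is bounded away from 0, by (c) if $j$ is odd and by (D) if $j$ is even. Proposition 2.2(iii) gives (3.1), and hence (a).

Suppose next that $\lambda_{jn}\to0$ along a subsequence, for some odd $j\ge3$. Take $a=f^{(j)}/f$. It is not a location direction, since $\eta_a(s)=(-\mathrm is)^j$. We show that $\beta_n(ca)\to\alpha$ along the subsequence, for every $c$.

Let $f_n(y)=\prod_if(y_i)$. For a homogeneous polynomial $\pi$ of degree $k$ on $\mathbb R^n$, let $|\pi|$ be the Euclidean norm of its coefficients, and put $H_\pi=(\pi(\nabla)f_n/f_n)(\varepsilon)$. Monomials in different sets of variables give orthogonal random variables, and at most $2^k$ monomials share a given set. Therefore $EH_\pi^2\le C_k|\pi|^2$.

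The polynomial $\pi-\pi\circ Q$ vanishes on $V^\perp$. By (4.2), every test $\chi(R)$ satisfies
$$E\chi H_\pi=E\chi H_{\pi\circ Q}. \tag{4.3}$$
Consider
$$\pi_m(t)=n^{-m/2}\sum_{l_1<\dots<l_m}t_{l_1}^j\cdots t_{l_m}^j.$$
The difference $\pi_m-\pi_1^m/m!$ has $O(n^{m-1})$ coefficients, each of size $O(n^{-m/2})$. The polynomial $(\pi_1\circ Q)^m$ is represented by the tensor $(n^{-1/2}\sum_lq_l^{\otimes j})^{\otimes m}$, whose norm is $\lambda_{jn}^{m/2}$ by (2.2). Applying (4.3) to $\pi_1^m$, we obtain
$$|E\chi H_{\pi_m}|\le C_m(n^{-1/2}+\lambda_{jn}^{m/2})\to0,\qquad m\ge1,$$
uniformly in $\chi$.

Finally,
$$\prod_l\big(1+cn^{-1/2}a(\varepsilon_l)\big)=1+\sum_{m\ge1}c^mH_{\pi_m},\qquad EH_{\pi_m}^2\le\|a\|^{2m}/m!.$$
This product is bounded in $L_2$ and has the expansion (2.1) for the direction $ca$. It therefore differs from the likelihood ratio by $o(1)$ in $L_1$. By dominated convergence in $m$, the power of $\chi$ exceeds its size by $o(1)$, uniformly in $\chi$. Thus (b) fails. □

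**5. Asymptotic efficiency.**

5.1. *The threshold $o(n)$.* Let $\Phi$ be the standard normal distribution function and $z_\alpha=\Phi^{-1}(1-\alpha)$. If $\mu$ were known, the best asymptotic power against $a$ would be $\Phi(\|a\|-z_\alpha)$.

Put $I_{Jn}(a)=\sum_{j\le J}\delta_{jn}^2(a)$. By Theorem 3.1(ii), the best test based linearly on $J$ components has power $\Phi(I_{Jn}(a)^{1/2}-z_\alpha)+o(1)$. We call the components *efficient at $a$* if
$$\lim_{J\to\infty}\limsup_{n}\big|\beta_n(a)-\Phi\big(I_{Jn}(a)^{1/2}-z_\alpha\big)\big|=0.$$

THEOREM 5.1. *Let $a\ne0$ be a direction orthogonal to $\psi$. For every sequence of designs,*
$$\beta_n(a)\to\Phi(\|a\|-z_\alpha)\quad\text{if and only if}\quad p=o(n).$$
*When $p=o(n)$, the components are efficient at $a$.*

In this range the martingale transform itself can also be used. Given $Y$, draw $\tilde\mu$ from the density on $V$ proportional to $\prod_if(Y_i-\mu_i)$, and put $\tilde\varepsilon=Y-\tilde\mu$. This device, and the first assertion below, are known; see Durbin (1961) and Johnson (2007).

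COROLLARY 5.1. *Under $H_0$, $\tilde\varepsilon$ is exactly an i.i.d. sample from $F$. If $p=o(n)$, then for every $b\in L_2(F)$ orthogonal to $1$ and $\psi$,*
$$n^{-1/2}\sum_i\{b(\tilde\varepsilon_i)-b(\varepsilon_i)\}=o_p(1)$$
*under $H_0$ and under* (1.1).

The transform $\mathcal L$ of Khmaladze and Koul (2004), Proposition 4.1, produces functions orthogonal to $1$ and $\psi$. Their transformed process, computed from $\tilde\varepsilon$, thus has the same null law as if the errors were observed. For all $p=o(n)$ it also has the same limiting shift.

5.2. *Normal errors.* For normal errors, the loss at $p\asymp n$ can be computed exactly. Expand $a=\sum_{j\ge1}a_jh_j$ in the orthonormal Hermite polynomials.

THEOREM 5.2. *Let $F=\Phi$. For every sequence of designs satisfying* (D) *and every direction $a$,*
$$\beta_n(a)-\Phi\big(I_n(a)^{1/2}-z_\alpha\big)\to0,\qquad I_n(a)=\sum_{j\ge2}\lambda_{jn}a_j^2,$$
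*and the components are efficient at $a$.*

For example, in a one-way layout with cells of size $k$,
$$\lambda_{jn}=(1-1/k)^j+(k-1)(-1/k)^j.$$
If instead $Q_{ii}\to1-\kappa$ uniformly and $\max_{i\ne l}|Q_{il}|\to0$, then $\lambda_{2n}\to1-\kappa$, while $\lambda_{jn}\to(1-\kappa)^j$ for $j\ge3$.

5.3. *Proofs.* Two facts will be used repeatedly.

First, let $\mathcal B$ be the real span of the real and imaginary parts of the $b_t$, for rational $t\in\mathbb T$. By Proposition 2.2(ii), $\mathcal B$ is dense in $\{1,\psi\}^\perp$.

Second, a fixed finite linear combination $T_n$ of the $Z_{nm}$ equals $k_n^TX_n$ with $\|k_n\|$ bounded. By (3.2),
$$\operatorname{dist}_{L_2}\big(T_n,\operatorname{span}(\zeta_{1n},\dots,\zeta_{Jn})\big)\le\nu_{J+1,n}^{1/2}\|k_n\|\le C2^{-J}. \tag{5.1}$$

PROOF OF THEOREM 5.1. *Sufficiency.* Let $p=o(n)$. We claim that
$$E|Z_n(0,t)-S_n(b_t)|^2\to0. \tag{5.2}$$
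Apply (2.6) to the real and imaginary parts of $\Lambda(y)=\sum_ig_{i,t}((Qy)_i)-\sum_ib_t(y_i)$, which has mean zero at $y=\varepsilon$. Its gradient is
$$\nabla\Lambda(\varepsilon)=Q\big(g'_{i,t}(R_i)-b_t'(\varepsilon_i)\big)_{i\le n}-P\big(b_t'(\varepsilon_i)\big)_{i\le n}.$$
We have $E(R_i-\varepsilon_i)^2=P_{ii}$, and the $b_t'(\varepsilon_i)$ are independent and centered. Together with (2.3), this gives $E\|\nabla\Lambda(\varepsilon)\|^2\le Cp$.

Next, $\partial_l^2\Lambda(y)=\sum_iQ_{il}^2g_{i,t}''((Qy)_i)-b_t''(y_l)$, and $\sum_{i\ne l}Q_{il}^2\le P_{ll}$. Hence
$$M_l\le C\min\big\{1,\ P_{ll}(1+|\varepsilon_l|)+|(Q\varepsilon^{(l)})_l|\big\}.$$
The variable $(Q\varepsilon^{(l)})_l$ is independent of $\varepsilon_l$ and has variance at most $P_{ll}$. By dominated convergence, $E(1+\varepsilon_l^4)M_l^2$ is at most a bounded function of $P_{ll}$ that tends to 0 with $P_{ll}$. As $n^{-1}\sum_lP_{ll}\to0$, (5.2) follows.

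The density of $\mathcal B$, (5.1) and (5.2) give $\lim_J\liminf_nI_{Jn}(a)=\|a\|^2$. On the other hand, $\beta_n(a)\le\Phi(\|a\|-z_\alpha)+o(1)$ by the Neyman–Pearson lemma. This proves sufficiency and efficiency.

*Necessity.* Suppose that, along a subsequence, $p/n\to\kappa>0$ and level $\alpha$ tests $\chi_n(R)$ have limiting power $\Phi(\|a\|-z_\alpha)$. By (2.1) and the uniqueness argument in the Neyman–Pearson lemma,
$$E(\chi_n-\chi_n^0)^2\to0,\qquad\chi_n^0:=\mathbb I\{S_n(a)>z_\alpha\|a\|\}. \tag{5.3}$$

There is a smooth $w$, compactly supported in $\{f>0\}$, with $\int w\,dy=0$ and $\int aw'\,dy\ne0$. Otherwise $a$ would be affine on that interval, and orthogonality to $1$ and $\psi$ would force $a=0$. Put $g=w/f$ and $k=w'/f$. These functions are bounded and centered, and $\langle a,k\rangle\ne0$.

Apply (4.2) to
$$G(y)=\sum_{i,l}P_{il}\,\partial_i\Big[w(y_l)\prod_{m\ne l}f(y_m)\Big],$$
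whose Fourier transform vanishes wherever $Pt=0$. We obtain $E\chi_nW_n=0$, where
$$W_n=n^{-1/2}\Big[\sum_lP_{ll}k(\varepsilon_l)+\sum_{i\ne l}P_{il}\psi(\varepsilon_i)g(\varepsilon_l)\Big].$$
Since $EW_n^2\le Cp/n$, (5.3) gives $E\chi_n^0W_n\to0$.

But $\chi_n^0$ is symmetric in the errors. Hence $c_n=E\chi_n^0\psi(\varepsilon_i)g(\varepsilon_l)$ is the same for all $i\ne l$. Bessel's inequality over the pairs $i<l$ shows that $c_n=O(1/n)$. As $\sum_{i\ne l}P_{il}=n-p$,
$$E\chi_n^0W_n=\frac pn\,E\chi_n^0S_n(k)+O(n^{-1/2})\to\kappa\,\frac{\langle a,k\rangle}{\|a\|}\,\Phi'(z_\alpha)\ne0.$$
This is a contradiction. □

PROOF OF COROLLARY 5.1. Under $H_0$, the law of $\tilde\varepsilon$ given $Y$ is the conditional law of $\varepsilon$ given $R$. So $\varepsilon$ and $\tilde\varepsilon$ are conditionally i.i.d. given $R$. The second moment of the displayed difference is therefore $2E\operatorname{Var}(S_n(b)\mid R)$. It tends to 0 by (5.2) and the density of $\mathcal B$. Contiguity covers (1.1). □

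PROOF OF THEOREM 5.2. Take independent standard normal vectors $\xi,\xi',\xi''$ and write
$$\varepsilon=Q\xi+P\xi',\qquad\varepsilon^*=Q\xi+P\xi''.$$
Let $S_n$ and $S_n^*$ be $S_n(a)$ computed from $\varepsilon$ and $\varepsilon^*$, and let $T_n=E[S_n\mid R]$. The correlation of $\varepsilon_i$ and $\varepsilon_l^*$ is $Q_{il}$, and $\lambda_{1n}=0$. Mehler's formula gives $\operatorname{Var}T_n=ES_nS_n^*=I_n(a)$.

Direct calculation shows that
$$E[b_t(\varepsilon_i)\mid R]=g_{i,t}(R_i),\qquad E\Big[\sum_i\varepsilon_i\Bigm|R\Big]=0.$$
Suppose that $a$ lies in the span of $\mathcal B$ and the function $y$, which is dense among all directions. Then $T_n$ is a fixed finite combination of the $Z_{nm}$. Proposition 2.1, applied to $(\xi,\xi',\xi'')$, shows that $(T_n,S_n-T_n,S_n^*-T_n)$ is asymptotically normal. Conditional expectation is a contraction, so this extends to every $a$. The three coordinates are uncorrelated.

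Pass to a subsequence with $I_n(a)\to I$. Put $v=\|a\|^2-I$ and $m_n(u)=E[e^{\mathrm iu(S_n-T_n)}\mid R]$. Then
$$Em_n(u)\to e^{-u^2v/2},\qquad E|m_n(u)|^2=Ee^{\mathrm iu(S_n-S_n^*)}\to e^{-u^2v}.$$
Thus $m_n(u)\to e^{-u^2v/2}$ in $L_2$.

Let $\chi_n(R)$ be any tests of level $\alpha$. In any weak limit $(\chi,T,N)$ of $(\chi_n,T_n,S_n-T_n)$, the variable $N$ is $N(0,v)$ and independent of $(\chi,T)$. By (2.1), the corresponding limit of the power is
$$E\chi e^{T+N-\|a\|^2/2}=E\chi e^{T-I/2}\le\Phi(I^{1/2}-z_\alpha).$$

Conversely, $I_{Jn}(a)$ is the squared norm of the projection of $T_n$ on the first $J$ components. By (5.1) and density, $\lim_J\limsup_n|I_{Jn}(a)-I_n(a)|=0$. So the bound is attained. □

**6. Unknown scale.** Consider the hypothesis $H_\sigma$ that $\varepsilon_1/\sigma$ has distribution function $F$ for some $\sigma>0$. Put $\hat\sigma^2=\|R\|^2/(n-p)$. The null law of $R/\hat\sigma$ is free of $\mu$ and $\sigma$. Let $\hat Z_n$ be $Z_n$ computed from $R/\hat\sigma$, minus its null expectation. Form the components from $\hat Z_n$ and its null covariance, as in Section 3.

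Call $a$ a *location-scale direction* if $af$ lies in the span of $f'$ and $(yf)'$. We keep $\beta_n$ for the envelope with known scale, which bounds the envelope for $H_\sigma$ from above.

THEOREM 6.1. *Theorems 3.1, 4.1 and 4.2 hold for $H_\sigma$, with location-scale directions in place of location directions and with $\eta_a$ in* (2.4) *replaced by*
$$\hat\eta_a(s)=\eta_a(s)-\tfrac12\,\eta_*(s)\int y^2a\,dF,\qquad\eta_*(s)=s\phi'(s)/\phi(s).$$
*Suppose in addition that $1+y\psi\in L_2(F)$, and that either $p=o(n)$ or $F=\Phi$. Then the components are efficient at every $a$ orthogonal to $\psi$ and $1+y\psi$.*

PROOF. Take $\sigma=1$ and put $B_n=\sqrt n(\hat\sigma^2-1)/2$. This is a bounded multiple of $n^{-1/2}\sum_i(R_i^2-Q_{ii})$, to which Proposition 2.1 applies. In particular, $B_n^2$ is uniformly integrable.

The derivatives $g_{i,t}'$ are bounded and $n^{-1}\sum_i|R_i|\le\hat\sigma$. Replacing $R$ by $R/\hat\sigma$ therefore changes $Z_n(x,t)$ by at most $C|B_n|$. By Taylor's formula, the change equals
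$$-B_n\,n^{-1}\sum_i\mathbb I\{Q_{ii}\ge x\}R_ig_{i,t}'(R_i)+o_p(1).$$
The average differs from its mean by $o_p(1)$. To see this, truncate $yg_{i,t}'(y)$ smoothly, using $ER_i^2\le1$, and apply (2.6). The mean is
$$c_n(x,t)=n^{-1}\sum_i\mathbb I\{Q_{ii}\ge x\}\sum_l\eta_*(tQ_{il}).$$
Uniform integrability now gives
$$E|\hat Z_n(x,t)-Z_n(x,t)+c_n(x,t)B_n|^2\to0.$$

Since $EB_nS_n(a)=\frac12\int y^2a\,dF$, Proposition 2.2(i) holds for $\hat Z_n$ with $\hat\eta_a$, up to $o(1)$ in (2.4). The function $\hat\eta_a$ has the same regularity as $\eta_a$. By Fourier inversion and (F2), it vanishes identically exactly for location-scale directions. It coincides with $\eta_a$ on the space $\mathcal E$ of Section 3 and for $a=f^{(j)}/f$, $j\ge3$. The proofs in Sections 3 and 4 therefore apply unchanged.

For the last assertion, note that $\int b_t(1+y\psi)\,dF=-\eta_*(t)$. Also, $c_n(0,t)\to\eta_*(t)$ if $p=o(n)$, and $c_n(0,t)=\lambda_{2n}\eta_*(t)$ if $F=\Phi$. Hence $B_n$ drops out asymptotically from every combination corresponding to a $b\in\mathcal B$ orthogonal to $1+y\psi$. Such $b$ are dense in $\{1,\psi,1+y\psi\}^\perp$, and the proofs of efficiency in Section 5 apply. □

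REMARK 6.1. For nonnormal $F$ and $p\asymp n$, the results above give the optimal rate and show that some loss of power is unavoidable. They do not determine the envelope, and efficiency of the components is not claimed in that case. Nonlinear regression with $p\asymp n$ is also left open.
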